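# Small fractional parts of polynomials beyond the exponent $1/(k(k-1))$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a real polynomial of degree $k$ with $f(0)=0$. We prove that $\min_{n\le P}\|f(n)\|\ll P^{-\rho+\varepsilon}$ with $\rho=2/(k(k+1))$, and also with $\rho=(4-o(1))/k^2$ as $k\to\infty$. This improves the best known exponent for every $k\ge5$, asymptotically by a factor of four. We also prove Weyl's inequality with exponent $2/((k+1)(k+2))$. This improves the exponent $1/(k(k-1))$ for every $k\ge6$, asymptotically by a factor of two.

## 1. Introduction

Write $\|t\|$ for the distance from $t$ to $\mathbb Z$, and put $e(t)=e^{2\pi it}$. Throughout, $f(x)=\alpha_kx^k+\dots+\alpha_0$ is a real polynomial. A problem going back to Hardy and Littlewood, Vinogradov and Heilbronn asks for which $\rho$ one has
$$\min_{1\le n\le P}\|f(n)\|\ll_{k,\varepsilon}P^{-\rho+\varepsilon}\qquad\text{whenever }f(0)=0. \tag{1.1}$$
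It is conjectured that $\rho=1$ is permissible. See [2] for the history.

### Previous results

Davenport [9] proved (1.1) with $\rho=1/(2^k-1)$, and Baker [1] with $\rho=2^{1-k}$. After the proof of the main conjecture in Vinogradov's mean value theorem [6, 13], Baker [3] obtained $\rho=1/(2k(k-1))$. Hu [11] recently removed the factor 2. The best known exponent is therefore $1/\Lambda_k$, where
$$\Lambda_k=\min\{2^{k-1},\,k(k-1)\}.$$

This is also the best known exponent in Weyl's inequality. Suppose that
$$|\alpha_k-a/q|\le q^{-2},\quad (a,q)=1,\qquad\text{and put}\quad \Xi=q^{-1}+P^{-1}+qP^{-k}. \tag{1.2}$$
Then $\sum_{n\le P}e(f(n))\ll P^{1+\varepsilon}\Xi^{1/\Lambda_k}$, by Weyl's method and by [5, Theorem 5]. Refinements for small degrees, special phases or restricted ranges of $q$ are surveyed in [11].

### New results

**Theorem 1.**

(a) For every $k\ge2$, the estimate (1.1) holds with $\rho=\dfrac{2}{k(k+1)}$.

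(b) For all integers $9\le J\le k$, it holds with
$$\rho=\frac{4(1-8/J)}{(k+1)(k+2)+2J^2}.$$
For large $k$, the choice $J=\lceil k^{2/3}\rceil$ gives $\rho=(4-O(k^{-2/3}))/k^2$.

**Theorem 2.** Let $k\ge3$ and assume (1.2). Then
$$\sum_{1\le n\le P}e(f(n))\ll_{k,\varepsilon}P^{1+\varepsilon}\,\Xi^{\frac{2}{(k+1)(k+2)}}.$$

**Theorem 3.** Let $k\ge3$ and assume (1.2). Then, for an arbitrary constant term $\alpha_0$,
$$\min_{1\le n\le P}\|f(n)\|\ll_{k,\varepsilon}P^{\varepsilon}\,\Xi^{\frac{4k}{(k+1)(k+2)^2}}.$$

The table gives the reciprocals of the exponents, rounded up.

| $k$ | 5 | 6 | 7 | 10 | 100 | 1000 |
|---|---|---|---|---|---|---|
| previous, $\Lambda_k$ | 16 | 30 | 42 | 90 | 9900 | 999000 |
| Theorem 1 | 15 | 21 | 28 | 55 | 4117 | 276198 |
| Theorem 2 | no gain | 28 | 36 | 66 | 5151 | 501501 |

For $5\le k\le9$, Theorem 1 appears to be new even for $f(x)=\alpha x^k$. For monomials of large degree, smooth Weyl sums give more [7]. We pass the exponent $1/(k(k-1))$ in both problems, but the conjecture $\rho=1$ remains open.

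### The method

We follow the hybrid scheme of Boklan and Wooley [4]. They obtain a larger saving from Vinogradov's mean value by applying it to a family of more than $P$ shifts, with coincidences controlled by an elementary count. The resulting estimate has full strength only on extreme minor arcs, of height about $P^2$. They treat the intermediate arcs by a separate major arc argument.

Their family consists of sums of three translations, through the Bombieri–Korobov estimate. Ours consists of the affine substitutions $f(y+dx)$, of which almost $P^2$ can be used. Lemma 8 treats the extreme minor arcs, and Lemma 9 treats the intermediate arcs. The use of translations alone is Vinogradov's method [12, Chapter 5]. Shifts by products are familiar from the work of Vinogradov, Korobov and Burgess.

A second factor of two in Theorems 1 and 3 comes from estimating directly the measure of the polynomials that avoid an interval (Proposition 5). The tool for this, Lemma 4, is an arithmetic analogue of the refined decoupling inequality of [10].

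### Notation and quoted results

Put $\mathbb T=\mathbb R/\mathbb Z$ and $s_m=m(m+1)/2$. We write $[x^i]F$ for the coefficient of $x^i$ in $F$. Implied constants may depend on the degree and on fixed parameters such as $\varepsilon$ and $\eta$, but never on $f$. The value of $\varepsilon$ may change from line to line. We may assume that $P$ is a large integer.

We use two deep results.

**(V)** (Bourgain–Demeter–Guth [6]; Wooley [13, Corollary 1.3].) One has
$$\int_{\mathbb T^k}\Big|\sum_{1\le x\le X}e(\beta_1x+\dots+\beta_kx^k)\Big|^{2s_k}d\boldsymbol\beta\ll X^{s_k+\varepsilon}.$$

**(W)** (Wooley [13, Theorem 3.1 and Corollary 3.2].) Let $m\ge1$ and $s=s_m$, and fix a prime $p>m$. For a finitely supported complex sequence $\mathbf c=(c_x)$, put
$$\Phi(\mathbf c)=\Big|\sum_xc_x\Big|^{2s}\Big(\sum_x|c_x|^2\Big)^{1-s},\qquad \Phi(\mathbf 0)=0 .$$
For each $\varepsilon>0$ there is $R=p^b$, with $b\ge1$, such that for all $\mathbf c$,
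$$\mathbb E_\gamma\,\Phi\big((c_xe(\gamma(x)))_{x}\big)\le R^\varepsilon\sum_{a=0}^{R-1}\mathbb E_\gamma\,\Phi\big((c_xe(\gamma(x)))_{x\equiv a\ (\mathrm{mod}\ R)}\big).$$
Here $\gamma(x)=R^{-m}(u_1x+\dots+u_mx^m)$, and $\mathbb E_\gamma$ averages over $u_1,\dots,u_m$ modulo $R^m$.

In the notation of [13, (3.6) and (3.8)], (W) is the bound $U^B_{s,m}\ll p^{B\varepsilon}U^{B,\lceil B/m\rceil}_{s,m}$ for $\varphi_j(t)=t^j$, multiplied by $\sum|c_x|^2$. We take $B=mb$, with $b$ large enough to absorb the implied constant.

## 2. Polynomials that avoid an interval

Let $\mathcal P_m\cong\mathbb T^{m+1}$ be the group of polynomials of degree at most $m$ with coefficients in $\mathbb T$, with its Haar probability measure. In this section $s,p,b,R,\Phi$ are as in (W).

**Lemma 4.** Let $\chi:\mathbb T\to\mathbb C$ be bounded and measurable. Suppose that $\chi(t+R^{-m})=e(hR^{-m})\chi(t)$ for all $t$, where $h$ is an integer prime to $p$. If $X=R^n$, then for any $\omega_x\in\mathbb T$,
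$$\int_{\mathcal P_m}\Phi\big((\chi(F(x)+\omega_x))_{0\le x<X}\big)\,dF\le X^{1+\varepsilon}\int_{\mathbb T}|\chi|^2 .$$

*Proof.* We use induction on $n$. For $n=0$ there is equality.

For $n\ge1$, replace $F$ by $F+\gamma$ and average over $\gamma$. We have
$$\chi(F(x)+\gamma(x)+\omega_x)=e(h\gamma(x))\,\chi(F(x)+\omega_x),$$
and $h\gamma$ has the same distribution as $\gamma$. Apply (W) for each $F$, and then undo the substitution. The integral is at most
$$R^\varepsilon\sum_{a=0}^{R-1}\int_{\mathcal P_m}\Phi\big((\chi(F(a+Rx)+\omega_{a+Rx}))_{0\le x<X/R}\big)\,dF .$$
The map $F(x)\mapsto F(a+Rx)$ is a surjective endomorphism of $\mathcal P_m$, so it preserves Haar measure. By induction, each of the $R$ integrals is at most $(X/R)^{1+\varepsilon}\int|\chi|^2$. ∎

Given $X,H\ge1$ and a sequence $\omega_x\in\mathbb T$, define
$$\mathcal A_m(X,H)=\{F\in\mathcal P_m:\ \|F(x)+\omega_x\|>1/H\text{ for all integers }1\le x\le X\}.$$

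**Proposition 5.** Uniformly in $(\omega_x)$, the set $\mathcal A_m(X,H)$ has measure $\ll X^\varepsilon(H/X)^{s_m}$.

*Proof.* Decreasing $X$ and increasing $H$ by bounded factors, we may assume that $X=R^n$ and $H=p^V$ with $V\ge1$. We may also assume that $H\le X$. After a translation, $x$ ranges over $0\le x<X$.

Define functions on $\mathbb T$ by
$$\psi_0=H\,\mathbf 1_{[0,1/H)},\qquad \psi_v(t)=p^{-v}\sum_{c\bmod p^v}\psi_0(t+cp^{-v}).$$
Then $0\le\psi_v\le H$ and $\int\psi_v=1$. The function $\psi_v$ has period $p^{-v}$, and $\psi_v=1$ for $v\ge V$. For $w\ge v$, averaging $\psi_v$ over translations by multiples of $p^{-w}$ gives $\psi_w$.

We may therefore write
$$\psi_v(t)-\psi_{v+1}(t)=\phi_v(p^vt),\qquad\text{where}\quad\sum_{c\bmod p}\phi_v(t+c/p)=0.$$
Put $B=mb$, so that $p^B=R^m$. For $h$ modulo $p^B$, set
$$\chi_{v,h}(t)=p^{-B}\sum_{c\bmod p^B}e(-hcp^{-B})\,\phi_v(t+cp^{-B}).$$
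Then $\phi_v=\sum_h\chi_{v,h}$. If $p\mid h$, then $\chi_{v,h}=0$. Otherwise $\chi_{v,h}$ satisfies the hypothesis of Lemma 4. The triangle inequality gives $|\chi_{v,h}(p^vt)|\le2\psi_{v+B}(t)$. Hence
$$|\chi_{v,h}(p^vt)|^2\le4H\psi_{v+B}(t),\qquad \int_{\mathbb T}|\chi_{v,h}|^2\le4H. \tag{2.1}$$

Now let $F\in\mathcal A_m(X,H)$, and put $\mu_v=X^{-1}\sum_x\psi_v(F(x)+\omega_x)$. Then $\mu_0=0$, and $\mu_v=1$ for $v\ge V$. So there is a largest $v<V$ with $|\mu_v-\mu_{v+1}|\ge1/V$. By maximality, $\mu_w\le2$ for all $w>v$, and in particular for $w=v+B$.

It follows that, for some $h$ prime to $p$, the sequence $c_x=\chi_{v,h}(p^vF(x)+p^v\omega_x)$ satisfies
$$\Big|\sum_xc_x\Big|\ge\frac{X}{Vp^B},\qquad \sum_x|c_x|^2\le8HX .$$
Thus $\Phi(\mathbf c)\gg V^{-2s}X^{s+1}H^{1-s}$.

The map $F\mapsto p^vF$ preserves Haar measure. By Lemma 4, (2.1) and Markov's inequality, the polynomials $F$ belonging to a given pair $(v,h)$ form a set of measure
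$$\ll\frac{X^{1+\varepsilon}H}{V^{-2s}X^{s+1}H^{1-s}}=V^{2s}X^\varepsilon(H/X)^s.$$
There are $O(V)$ pairs $(v,h)$, and $V\ll\log X$. ∎

Partition $\mathcal P_m$ into *cells* by cutting the circle of $x^i$-coefficients into $\lceil2(m+1)HX^i\rceil$ equal arcs, for $0\le i\le m$. If $F$ and $G$ lie in the same cell, then
$$\|F(x)-G(x)\|\le 1/(2H)\qquad(x\in\mathbb Z,\ |x|\le X). \tag{2.2}$$

**Corollary 6.** The set $\mathcal A_m(X,H)$ meets $\ll X^\varepsilon H^{s_{m+1}}$ cells.

*Proof.* By (2.2), every such cell lies in $\mathcal A_m(X,2H)$. Each cell has measure $\gg H^{-m-1}X^{-s_m}$. Apply Proposition 5, and note that $s_m+m+1=s_{m+1}$. ∎

**Proof of Theorem 1(a).** Suppose that $f(0)=0$ and that $\|f(n)\|>1/H$ for $1\le n\le2X$. Take $m=k-1$ and $\omega_x=\alpha_kx^k$. For integers $0\le y\le X$, the polynomials
$$F_y(x)=f(x+y)-\alpha_kx^k$$
lie in $\mathcal A_{k-1}(X,H)$.

They lie in distinct cells. Indeed, if $F_y$ and $F_{y'}$ shared a cell with $y'<y$, then (2.2) at $x=-y'$ would give $\|f(y-y')\|\le1/(2H)$.

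Corollary 6 now gives $X\ll X^\varepsilon H^{s_k}$, so $1/H\ll X^{-1/s_k+\varepsilon}$. Take $X=P/2$. ∎

## 3. Affine substitutions

From now on $P=DN$, where $N=P^\nu$ and $0<\nu<1$ is fixed. Call a set $\mathcal D$ of integers *admissible* if
$$\mathcal D\subset[cD,D],\qquad|\mathcal D|\ge cD(\log P)^{-1/c},$$
where $c>0$ depends only on the fixed parameters.

A *collision* is a quadruple of integers $(d,y,d',y')$, with $d,d'\in\mathcal D$ and $|y|,|y'|\le P$, such that
$$\big\|[x^i]\big(f(y+dx)-f(y'+d'x)\big)\big\|\le N^{-i}\qquad(1\le i\le k). \tag{3.1}$$
Let $\mathcal C$ be the number of collisions, and put $\kappa=\mathcal C/(|\mathcal D|P)^2$.

**Lemma 7.** Let $\mathcal D$ be admissible.

(i) One has $\sum_{n\le P}e(f(n))\ll P^{1+\varepsilon}\kappa^{1/(k(k+1))}$.

(ii) If $\|f(n)\|>1/H$ for $1\le n\le2P$, then $\kappa\gg P^{-\varepsilon}H^{-s_{k+1}}$.

*Proof.* (i) Put $K=2s_k$ and $X=\lceil2N/c\rceil$. Let
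$$E(\boldsymbol\beta)=\sum_{1\le x\le X}e(\beta_1x+\dots+\beta_kx^k),$$
and let $E^*(\boldsymbol\beta)$ be the largest modulus of the same sum over a subinterval of $[1,X]$. Cut $\mathbb T^k$ into boxes $\mathcal B$ with sides $X^{-1},\dots,X^{-k}$.

If $G$ is a trigonometric polynomial whose frequencies in the $i$th variable are $O(X^i)$, then
$$\sum_{\mathcal B}\sup_{\mathcal B}|G|^2\ll X^{s_k}\int_{\mathbb T^k}|G|^2 .$$
This is the large sieve. It follows on applying $\sup_I|\phi|^2\ll|I|^{-1}\int_I|\phi|^2+|I|\int_I|\phi'|^2$ in each variable and then using Parseval's identity.

Take $G=E(\beta_1+t,\beta_2,\dots,\beta_k)^{s_k}$. By (V), the right side is $O(X^{K+\varepsilon})$, uniformly in $t$. Since
$$E^*(\boldsymbol\beta)\le\int_0^1|E(\beta_1+t,\beta_2,\dots,\beta_k)|\min(X,\|t\|^{-1})\,dt,$$
Minkowski's inequality gives
$$\sum_{\mathcal B}\sup_{\mathcal B}(E^*)^K\ll N^{K+\varepsilon}. \tag{3.2}$$

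Let $S=\sum_{n\le P}e(f(n))$. For $d\in\mathcal D$ and $-P<y\le0$, let $S_{d,y}$ be the part of $S$ with $n\equiv y\pmod d$. Then
$$\sum_y|S_{d,y}|\ge\lfloor P/d\rfloor\,|S|\gg N|S|.$$
When we write $n=y+dx$, the variable $x$ runs over a subinterval of $[1,X]$. So $|S_{d,y}|\le E^*(\boldsymbol\beta)$, where $\beta_i=[x^i]f(y+dx)$.

Let $n(\mathcal B)$ count the pairs $(d,y)$ for which this point lies in $\mathcal B$. Then $\sum n(\mathcal B)=|\mathcal D|P$ and $\sum n(\mathcal B)^2\le\mathcal C$. Hölder's inequality and (3.2) give
$$|\mathcal D|N|S|\ll\sum_{\mathcal B}n(\mathcal B)\sup_{\mathcal B}E^*\ll(|\mathcal D|P)^{1-2/K}\mathcal C^{1/K}N^{1+\varepsilon}=|\mathcal D|P\kappa^{1/K}N^{1+\varepsilon}.$$

(ii) Take $\omega_x=0$. The $|\mathcal D|P$ polynomials $f(y+dx)$, with $d\in\mathcal D$ and $1\le y\le P$, lie in $\mathcal A_k(N,H)$. By Corollary 6 they occupy $\ll P^\varepsilon H^{s_{k+1}}$ cells. Any two in the same cell give a collision. The claim follows from the Cauchy–Schwarz inequality. ∎

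## 4. Counting collisions

To count the collisions with given $d,d'$, we fix one of them, $(d,y,d',y')$. We write any other as $(d,y+u,d',y'+u')$, where $|u|,|u'|\le2P$, and put
$$\Delta=ud'-u'd .$$
The value of $\Delta$ determines $u$ modulo $d/\gcd(d,d')$, and then $u$ determines $u'$. Hence
$$\text{each value of }\Delta\text{ arises from }O(N\gcd(d,d'))\text{ pairs }(u,u'). \tag{4.1}$$

### Extreme minor arcs

**Lemma 8.** Let $2\le j\le k$ and $\eta>0$. Let $q_0$ be an integer with $1\le q_0\le Q_0$ and $\|q_0\alpha_i\|\le Q_0P^{-i}$ for $j<i\le k$. Suppose that
$$M\ge Q_0DP^{1+\eta},\qquad M^2P^\eta\le N^j,$$
and that $\|m\alpha_j\|>MP^{-j}$ for all integers $1\le m\le M$. Then there is an admissible $\mathcal D$ with $\kappa\ll P^\varepsilon/(PD)$.

*Proof.* **Step 1: choice of $\mathcal D$.** Call a positive integer $d$ *good* if
$$\|m\alpha_jd^j\|>M(d/P)^j\qquad(1\le m\le M).$$
By hypothesis, 1 is good. Put $L=\lceil2k/\eta\rceil$ and $Z=D^{1/L}$, so that $Z^j\le P^{\eta/2}$.

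Let $d\le Z^{L-1}$ be good. Suppose that $\ell\in(Z/2,Z]$ is a prime for which $d\ell$ is not good. Then there are integers $a$ and $1\le m\le M$ with
$$\Big|\alpha_jd^j-\frac a{m\ell^j}\Big|\le\frac Mm\Big(\frac dP\Big)^j. \tag{4.2}$$
The fractions arising from two such primes $\ell,\ell'$ differ by at most $2M^2(d/P)^j/(mm')$. This is less than $1/(mm'\ell^j\ell'^j)$, because
$$2M^2(d\ell\ell'/P)^j\le2M^2(Z/N)^j\le2P^{-\eta/2}<1 .$$
So all these fractions equal a single reduced fraction $a_0/m_0$, with $m_0\le MZ^j\le P^k$.

If $\ell\nmid m_0$, then $m_0\mid m$, and (4.2) gives $\|m_0\alpha_jd^j\|\le M(d/P)^j$. This is impossible, since $d$ is good. Hence $\ell\mid m_0$. Thus $d\ell$ is good for all but $O(\log P)$ primes $\ell\in(Z/2,Z]$.

Apply this $L$ times, starting from $d=1$. Each resulting product arises at most $L!$ times. We obtain a set $\mathcal D\subset[2^{-L}D,D]$ of $\gg D(\log P)^{-L}$ good integers. It is admissible, and
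$$\|m\alpha_jd^j\|\gg MN^{-j}\qquad(d\in\mathcal D,\ 1\le|m|\le M). \tag{4.3}$$

**Step 2: the count.** Consider two collisions with the same $d,d'$. Multiply the conditions (3.1) for $i=j$ and $i=j-1$ by $q_0$. The coefficients $\alpha_l$ with $l>j$ contribute $O(Q_0N^{-i})$ modulo 1, since
$$\|q_0\alpha_ld^iy^{l-i}\|\le Q_0P^{-l}D^iP^{l-i}=Q_0N^{-i}.$$
The condition for $i=j$ therefore gives
$$\|q_0\alpha_j(d^j-d'^j)\|\ll Q_0N^{-j}.$$
Subtracting the two conditions for $i=j-1$ removes $\alpha_{j-1}$, and gives
$$\|jq_0\alpha_j(d^{j-1}u-d'^{j-1}u')\|\ll Q_0N^{1-j}.$$
Now use the identity
$$d^j\Delta=dd'(d^{j-1}u-d'^{j-1}u')-u'd\,(d^j-d'^j).$$
Since $D^2N=PD$, it yields
$$\|jq_0\Delta\,\alpha_jd^j\|\ll Q_0PDN^{-j}\le P^{-\eta}MN^{-j}.$$
Also $|jq_0\Delta|\ll Q_0PD\le P^{-\eta}M$. By (4.3), $\Delta=0$.

Hence (4.1) gives
$$\mathcal C\ll N\sum_{d,d'\le D}\gcd(d,d')\ll ND^2\log P=PD\log P,$$
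and the bound for $\kappa$ follows. ∎

### Intermediate arcs

For $1\le j\le k$, define the *height*
$$Q_j=\min_{q\ge1}\Big(q+\max_{j\le i\le k}P^i\|q\alpha_i\|\Big).$$

**Lemma 9.** Let $2\le j\le k$ and $\eta>0$, and suppose that $Q:=Q_j\le N^{j-1}P^{-\eta}$. Let $q$ attain the minimum, and let $r$ be the product of the distinct primes dividing $q$. Then there is an admissible $\mathcal D$ with
$$\kappa\ll P^\varepsilon\Big(\frac1{PD}+\frac1{DQ}+\frac1{rQ}\Big).$$
If $j=k$, this holds with $Q$ in place of $r$.

*Proof.* Let $\mathcal D$ be the set of primes in $(D/2,D]$ that do not divide $q$. It is admissible, since $q\le P^k$.

For $i\ge j$, write $\alpha_i=a_i/q+\theta_i$ with $a_i\in\mathbb Z$ and $|q\theta_i|=\|q\alpha_i\|$. By the minimality of $q$, we have $\gcd(q,a_j,\dots,a_k)=1$. Put
$$T=1+\max_{i\ge j}P^i|\theta_i|,\qquad g(z)=\sum_{i\ge j}a_iz^i,\qquad\theta(z)=\sum_{i\ge j}\theta_iz^i .$$
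Then $Q=qT$.

**Step 1: separating the rational and real parts.** Consider two collisions with the same $d,d'$. For a polynomial $\varphi$, write
$$A_\varphi(x)=\varphi(y+dx)-\varphi(y'+d'x),\qquad \tilde A_\varphi(x)=\varphi(y+u+dx)-\varphi(y'+u'+d'x).$$
For $i\ge j$ we have $[x^i]A_f=q^{-1}[x^i]A_g+[x^i]A_\theta$. For $i\ge j-1$ we have
$$[x^i]A_\theta\ll TN^{-i}\le P^{-\eta}/q .$$
A multiple of $1/q$ at distance less than $1/q$ from $\mathbb Z$ is an integer. So (3.1) forces
$$[x^i]A_g\equiv0\pmod q,\qquad|[x^i]A_\theta|\le N^{-i}\qquad(i\ge j). \tag{4.4}$$
The same holds for $\tilde A$.

The terms of $f$ of degree below $j$ contribute equally to $[x^{j-1}]A_f$ and $[x^{j-1}]\tilde A_f$. So the same argument gives
$$[x^{j-1}](\tilde A_g-A_g)\equiv0\pmod q,\qquad|[x^{j-1}](\tilde A_\theta-A_\theta)|\le2N^{1-j}. \tag{4.5}$$

**Step 2: constraints on $\Delta$.** We claim that
$$q\mid k!^2\Delta,\qquad\Delta\ll PD/T. \tag{4.6}$$
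Put $t=u'/d'$ and $\tau=u-dt=\Delta/d'$. These make sense both in $\mathbb R$ and in $\mathbb Z/q\mathbb Z$. Write $\nabla\varphi(z)=\varphi(z+\tau)-\varphi(z)$. Over either ring,
$$\tilde A_\varphi(x)-A_\varphi(x+t)=\nabla\varphi(z),\qquad\text{where } z=y+dt+dx. \tag{4.7}$$
For $\deg\varphi\le k$ we also have Newton's formula
$$k!\,\tau\varphi'(z)=\sum_{n=1}^k(-1)^{n-1}\frac{k!}n\nabla^n\varphi(z). \tag{4.8}$$
This is a polynomial identity with integer coefficients, so it too holds over either ring.

First take $\varphi=g$ and work modulo $q$. By (4.4) and (4.5), the left side of (4.7) has degree at most $j-2$. Since $d$ is a unit, $\nabla g(z)$ has degree at most $j-2$, and hence so does each $\nabla^ng$ with $n\ge1$. By (4.8), $k!\,i\,a_i\tau\equiv0$ for $j\le i\le k$. Since $\gcd(q,a_j,\dots,a_k)=1$, we get $q\mid k!^2\Delta$.

Next take $\varphi=\theta$ and work over $\mathbb R$. Here $t\ll N$ and $\tau\ll P$. By (4.4) and (4.5), the coefficient of $x^i$ on the left of (4.7) is $O(N^{-i})$ for $i\ge j-1$. Substitute $x=z/d-(y/d+t)$, where $y/d+t\ll N$. This gives
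$$[z^i]\nabla\theta\ll P^{-i}\qquad(i\ge j-1).$$
Since $\tau\ll P$, the same bounds hold for $\nabla^n\theta$ with $1\le n\le k$. By (4.8), $\tau\theta_i\ll P^{1-i}$ for $i\ge j$. Thus $\tau T\ll P$, which completes the proof of (4.6).

By (4.6), $\Delta$ takes $O(1+PD/Q)$ values. If $d\ne d'$, then (4.1) shows that there are $O(N(1+PD/Q))$ collisions with these $d,d'$.

If $d=d'$, then $\Delta=d(u-u')$. So $q\mid k!^2(u-u')$ and $u-u'\ll P/T$. In this case there are $O(P(1+P/Q))$ collisions.

**Step 3: constraints on $d'$.** Fix $d$. For a prime $\ell\mid q$, let $i\ge j$ be the largest index with $\ell\nmid a_i$. Then (4.4) gives $d'^i\equiv d^i\pmod\ell$, which leaves at most $k$ classes for $d'$ modulo $\ell$. So $d'$ lies in $O(P^\varepsilon)$ classes modulo $r$, and it takes $O(P^\varepsilon(1+D/r))$ values.

If $j=k$, then (4.4) gives more, namely $d'^k\equiv d^k\pmod q$ and $|\theta_k(d^k-d'^k)|\le N^{-k}$. The first condition leaves $O(P^\varepsilon)$ classes modulo $q$, since $(d,q)=1$. The second gives $d-d'\ll D/T$. So $d'$ takes $O(P^\varepsilon(1+D/Q))$ values.

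Combining Steps 2 and 3, we obtain
$$\mathcal C\ll DP\Big(1+\frac PQ\Big)+P^\varepsilon DN\Big(1+\frac Dr\Big)\Big(1+\frac{PD}Q\Big),$$
with $Q$ in place of $r$ when $j=k$. Divide by $(|\mathcal D|P)^2\gg D^2P^{2-\varepsilon}$ and use $DN=P$. ∎

## 5. Proofs of Theorems 2 and 3

We may assume that $\Xi\le1$. We first check that
$$1/Q_k\le2\Xi. \tag{5.1}$$
Let $q'$ attain the minimum defining $Q_k$. If $q'\ge q/2$, then $Q_k\ge q/2$. Otherwise $\|q'\alpha_k\|\ge1/q-q'/q^2\ge1/(2q)$, so $Q_k\ge P^k/(2q)$. This proves (5.1).

Let $\eta>0$ be small, and put
$$N=P^{(4+3\eta)/(k+2)},\qquad D=P/N,\qquad M=DP^{1+\eta}.$$
Then $M^2P^\eta=N^k$.

If $Q_k>2M$, then $\|m\alpha_k\|>MP^{-k}$ for $1\le m\le M$. So Lemma 8 applies with $j=k$ and $q_0=Q_0=1$.

If $Q_k\le2M$, then $Q_k\le2N^{k/2}\le N^{k-1}P^{-\eta}$, because $k\ge3$ and $\eta$ is small. So Lemma 9 applies with $j=k$.

In both cases there is an admissible $\mathcal D$ with
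$$\kappa\ll P^\varepsilon\Big(\frac1{PD}+\frac1{DQ_k}+\frac1{Q_k^2}\Big).$$
Now $1/P\le\Xi$ and $1/D\le P^\eta\,\Xi^{(k-2)/(k+2)}$. Together with (5.1), these give
$$\kappa\ll P^{\varepsilon+\eta}\,\Xi^{2k/(k+2)}. \tag{5.2}$$
Since $\eta$ is arbitrarily small, Theorem 2 follows from (5.2) and Lemma 7(i).

If $\|f(n)\|>1/H$ for $1\le n\le2P$, then (5.2) and Lemma 7(ii) give
$$H^{-(k+1)(k+2)/2}\ll P^{\varepsilon+\eta}\,\Xi^{2k/(k+2)}.$$
Replacing $P$ by $\lfloor P/2\rfloor$ changes $\Xi$ by a bounded factor, so Theorem 3 follows. ∎

## 6. Proof of Theorem 1(b)

Let $\rho$ be as in the statement, and put
$$N=P^{8/J},\qquad D=P^{1-8/J},\qquad H=P^\rho,\qquad\eta=1/J .$$
The definition of $\rho$ says that $D^2=H^{s_{k+1}+J^2}$.

Suppose that $f(0)=0$ and that $\|f(n)\|>1/H$ for $1\le n\le2P$. It suffices to reach a contradiction for large $P$. By Lemma 7(ii), every admissible $\mathcal D$ satisfies
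$$\kappa\gg P^{-\varepsilon}H^{J^2}D^{-2}. \tag{6.1}$$
In particular, no admissible $\mathcal D$ has $\kappa\ll P^\varepsilon/(PD)$.

**Step 1: $Q_J\le P^2$.** Suppose not, and let $j\ge J$ be the largest index with $Q_j>P^2$. Put $Q_0=P^2$. There is $q_0\le Q_0$ with $\|q_0\alpha_i\|\le Q_0P^{-i}$ for all $i>j$; when $j=k$ we take $q_0=1$.

Put $M=Q_0DP^{1+\eta}=P^{4-7/J}$. Then $M^2P^\eta\le P^8\le N^j$. The conclusion of Lemma 8 contradicts (6.1), so its last hypothesis must fail. That is, some $1\le m\le M$ has $\|m\alpha_j\|\le MP^{-j}$.

The denominator $mq_0$ now shows that
$$Q_j\le2MP^2\le P^7\le N^{j-1}P^{-\eta}.$$
So Lemma 9 applies. Since $Q_j>P^2$, it gives $\kappa\ll P^\varepsilon/(PD)$. This again contradicts (6.1).

**Step 2: lowering the degree.** Apply Lemma 9 with $j=J$, and let $q$ and $r$ be as in that lemma. Since $Q_J\ge r$, it gives $\kappa\ll P^\varepsilon(D^{-2}+r^{-2})$. Comparing this with (6.1), we find that
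$$X:=D/r\gg P^{-\varepsilon}H^{J^2/2}. \tag{6.2}$$

We now pass to a progression on which the terms of degree at least $J$ are negligible. This is a standard device for powerful moduli, used recently in [8]. Put
$$d=\prod_{\ell^v\,\|\,q}\ell^{\lceil v/J\rceil},$$
the product being over the prime powers exactly dividing $q$. Then $q\mid d^J$ and $d\le rq^{1/J}\le rP^{2/J}$.

Let $n=dx$ with $1\le x\le X$. Then $n\le P^{1-6/J}$. For $i\ge J$ we have $q\mid n^i$, and so
$$\|\alpha_in^i\|\le n^i\|q\alpha_i\|\le P^2(n/P)^i\le P^{-4}.$$
By Theorem 1(a) in degree $J-1$, together with (6.2), we can choose $1\le x\le X$ so that
$$\Big\|\sum_{1\le i<J}\alpha_id^ix^i\Big\|\ll X^{-\frac2{J(J-1)}+\varepsilon}\ll P^\varepsilon H^{-J/(J-1)}.$$
For this $x$ we have $1\le n\le P$ and
$$\|f(n)\|\ll P^{-4}+P^\varepsilon H^{-J/(J-1)}.$$
When $\varepsilon$ is small and $P$ is large, this gives $\|f(n)\|<1/H$, which is the required contradiction. ∎
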